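# Unexpected points on odd degree hyperelliptic curves: trivial Mordell–Weil groups and densities tending to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Order the genus $g$ hyperelliptic curves over $\mathbb Q$ with a marked rational Weierstrass point by height. We prove that for every $g\ge2$ a positive proportion have trivial Mordell–Weil group. These curves have no unexpected points of any degree $d\le 2g$, and this range is optimal. We also prove that for $d<g$ the curves with no unexpected point of degree at most $d$ have lower density at least $1-16g(g+3)2^{d-g}$. Both results are unconditional.

## 1. Introduction

Fix $g\ge 2$. Let $\mathcal F_g$ be the set of separable polynomials
$$f=x^{2g+1}+a_2x^{2g-1}+\dots+a_{2g+1}\in\mathbb Z[x]$$
that are *minimal*, meaning that no prime $p$ satisfies $p^{2i}\mid a_i$ for all $i$. Densities in $\mathcal F_g$ refer to the height $H(f)=\max|a_i|^{1/i}$. Let $C=C_f$ be the smooth projective curve $y^2=f(x)$, with point at infinity $\infty$ and Jacobian $J=J_f$. Let $W_d\subset J$ be the locus of classes $[D-d\infty]$ with $D$ effective of degree $d$.

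A point $P\ne\infty$ of $C(\overline{\mathbb Q})$ is *unexpected* if $\mathbb Q(P)=\mathbb Q(x(P))$. Thus every point $P\neq\infty$ of odd degree is unexpected. A point of even degree $d$ is unexpected unless it is pulled back from a point of degree $d/2$ on $\mathbb P^1$.

### Previous results

* Gunther and Morrow [GM] proved the following under an unproved tropical transversality assumption. For $1<d<g$, a positive proportion of the curves have at most $B_d$ unexpected points of degree $d$, where $B_d$ depends only on $d$. One may take $B_2=24$ and $B_3=114$.
* For $d=1$, Poonen and Stoll [PS] proved that $C(\mathbb Q)=\{\infty\}$ for a positive proportion of curves when $g\ge3$, and that the lower density is at least $1-(12g+20)2^{-g}$. Romano and Thorne [RT] obtained a positive proportion for $g=2$.
* For $d=2$ and $g\ge4$, Laga and Swaminathan [LS] proved unconditionally that a proportion at least $2^{-4g^2-6g-7}$ have no unexpected rational or quadratic points. They raised the problem of showing that the proportion tends to $1$ as $g\to\infty$.

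The papers [PS] and [LS] allow an $x^{2g}$ term and non-minimal equations, which makes little difference; see [PS, §2].

I know of no earlier result excluding unexpected points of any degree $d\ge3$ for a positive proportion of $\mathcal F_g$. The average Selmer size computed by Bhargava and Gross [BG] gives a positive proportion of Jacobians of rank at most $1$. To my knowledge, a positive proportion of rank $0$ was not known for any $g\geq 2$.

### New results

**Theorem 1.** *For every $g\ge2$, the set of $f\in\mathcal F_g$ with $\operatorname{Sel}_2(J_f)=0$ and $J_f(\mathbb Q)=0$ has positive lower density. These curves have no unexpected points of degree at most $2g$.*

So the main theorem of [GM] holds unconditionally, with $B_d=0$, simultaneously for all $d\le2g$. The range cannot be enlarged. Indeed, by Hilbert irreducibility $f(x)-b^2$ is irreducible for infinitely many $b\in\mathbb Q$, so every curve has infinitely many unexpected points of degree $2g+1$.

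**Theorem 2.** *Let $1\le d<g$. The set of $f\in\mathcal F_g$ with $W_d(\mathbb Q)=\{0\}$ has lower density at least*
$$1-16\,g(g+3)\,2^{d-g}.$$
*These curves have no unexpected points of degree at most $d$. In particular, for fixed $\varepsilon>0$, the lower density of curves with no unexpected point of degree at most $g-(2+\varepsilon)\log_2 g$ tends to $1$ as $g\to\infty$.*

The case $d=2$ solves the problem raised in [LS]. For $d=1$ the bound of [PS] is stronger. The density is not expected to tend to $1$ for $d=g$, since $W_g=J$ and conjecturally half of the Jacobians have rank $1$.

### Methods

For Theorem 1 we lower Selmer ranks by quadratic twisting, as in Mazur–Rubin [MR]. We construct a family of positive density in which four fixed twists change the Selmer conditions at only one prime.

Theorem 2 follows the Selmer group Chabauty strategy of [PS], phrased in terms of division by powers of $2$ as in [St2]. The new ingredient is a $2$-adic estimate for $W_d$ that holds for arbitrary reduction. It uses Kempf's determinantal description of $W_d$ [K] and the fact that $y^2=f(x)$ is inseparable modulo $2$. No count of zeros of power series in several variables is needed.

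## 2. Preliminaries

Let $\mathcal U_p\subset\mathbb Z_p^{2g}$ be the open set of separable polynomials of the above shape over $\mathbb Z_p$ that are minimal at $p$. Its volume is $1-p^{-2g(2g+3)}$. The number of $f\in\mathcal F_g$ with $H(f)<X$ is asymptotic to a positive constant times $X^{g(2g+3)}$. Finitely many conditions $f\in\Omega_p$, with $\Omega_p\subset\mathcal U_p$ compact and open, define a set of density $\prod_p\operatorname{vol}\Omega_p/\operatorname{vol}\mathcal U_p$.

We use the following published results.

**(A) Local triviality** [PS, §8]. Let $f_0\in\mathcal U_p$ and $A=J_{f_0}(\mathbb Q_p)$. Over every sufficiently small ball $\Omega$ around $f_0$, the family of $p$-adic Lie groups $J_f(\mathbb Q_p)$ is analytically isomorphic to $\Omega\times A$.

**(B) Equidistribution** [BG, Theorems 11.1 and 12.4]. Let $\Omega$ be a sufficiently small ball as in (A). Let $F\subset\mathcal F_g$ be a nonempty family defined by $f\in\Omega$ and finitely many congruence conditions at other primes. For each $\sigma\in A/2A$, the average over $F$ of the number of nonzero elements of $\operatorname{Sel}_2(J_f)$ with local image $\sigma$ is $2/\#(A/2A)$.

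**(C) Torsion** [PS, §8]. The group $J_f(\mathbb Q)$ is torsion-free for a set of $f$ of density $1$. (By (A), the order of the torsion subgroup is bounded on small $2$-adic balls. For each prime $\ell$, Hilbert irreducibility excludes points of order $\ell$ outside a set of density $0$.)

**(D) Squarefree discriminants.** The upper density of those $f\in\mathcal F_g$ with $\ell^2\mid\operatorname{disc}f$ for some prime $\ell>Y$ tends to $0$ as $Y\to\infty$.

For the family of all monic polynomials, (D) follows from [BSW, Theorem 4.1], which expresses the complementary density as the tail of a convergent Euler product. It passes to $\mathcal F_g$ because the map $(f,r)\mapsto f(x+r)$, for $H(f)<X$ and integers $0\le r<X$, is injective, preserves discriminants, and produces polynomials of height $O_g(X)$.

**(E) Subanalytic sets** [DD]. Projections of semianalytic subsets of $\mathbb Z_p^{m+n}$ to $\mathbb Z_p^m$ are subanalytic. Subanalytic sets are stable under Boolean operations and closure, and those with empty interior have measure zero. In particular, the boundary of a subanalytic set has measure zero.

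The assertions about unexpected points in both theorems follow from the next lemma.

**Lemma 2.1.** *If $C$ has an unexpected point of degree $e\le d\le 2g$, then $W_d(\mathbb Q)\neq\{0\}$.*

*Proof.* Let $D$ be the sum of the conjugates of the point. Then $[D-e\infty]\in W_e(\mathbb Q)\subset W_d(\mathbb Q)$. A function whose only pole is at $\infty$, of order at most $2g$, is a polynomial in $x$. So if the class were zero, $D$ would be a sum of fibres of $x$. But $D$ is reduced and its points have distinct $x$-coordinates. ∎

## 3. Proof of Theorem 1

Fix primes $p,q>2g+1$, both $\equiv1\pmod 8$, with $q$ a nonsquare modulo $p$. Consider the following conditions on $f\in\mathcal F_g$.

**(a)** For some $r\in\mathbb Z_p$ there is a factorization $f(x+r)=x\,h_1(x)h_2(x)$ into monic polynomials over $\mathbb Z_p$, where $h_1\equiv x^2-p\pmod{p^2}$, and $h_2\bmod p$ is the minimal polynomial of a generator of $\mathbb F_{p^{2g-2}}^\times$.

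**(b)** The polynomial $f$ is irreducible modulo $q$.

**(c)** For every prime $\ell\ne p$, we have $\ell^2\nmid\operatorname{disc}f$.

For $m\in\{1,p,q,pq\}$, put $f_m(x)=m^{2g+1}f(x/m)$. This defines the quadratic twist of $C_f$ by $m$, and $H(f_m)=mH(f)$. If $f_m$ were not minimal at a prime $\ell\mid m$, then $f\equiv x^{2g+1}\pmod\ell$. Hence (a) and (b) imply $f_m\in\mathcal F_g$.

**Proposition 3.1.** *Suppose that $f$ satisfies (a)–(c) and that $\operatorname{Sel}_2(J_f)\to J_f(\mathbb Q_p)/2J_f(\mathbb Q_p)$ is injective. Then $\operatorname{Sel}_2(J_{f_m})=0$ for some $m\in\{1,p,q,pq\}$.*

*Proof.* Identify each $J_{f_m}[2]$ with $J[2]$, compatibly with the Weil pairings. Let $L_v(m)\subset H^1(\mathbb Q_v,J[2])$ be the Kummer image of $J_{f_m}(\mathbb Q_v)$. It is its own annihilator under the nondegenerate symmetric Tate pairing $\langle\ ,\ \rangle_v$, whose values we take in $\mathbb F_2$. For an odd prime $v$ it has order $\#J[2](\mathbb Q_v)=2^{k-1}$, where $k$ is the number of irreducible factors of $f$ over $\mathbb Q_v$.

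*Step 1: for $v\ne p$, the group $L_v(m)$ does not depend on $m$.*

For $v=2$ and $v=\infty$, each $m$ is a local square. For $v=q$, all four groups vanish by (b).

For any other prime $v=\ell$, we have $\ell^2\nmid\operatorname{disc}f_m$. The Weierstrass model is therefore regular with geometrically integral special fibre, so the Néron model has connected special fibre. Hence $J_{f_m}(\mathbb Q_\ell^{\rm nr})$ is $2$-divisible, and $L_\ell(m)$ lies in the unramified subgroup. Both groups have order $\#J[2](\mathbb Q_\ell)$, so they are equal.

*Step 2: the four conditions at $p$.*

Translate so that $f=xh_1h_2$. Put $K_i=\mathbb Q_p(\theta_i)$, where $h_i(\theta_i)=0$.

* The field $K_1$ is ramified quadratic. In it $p$ is a square, and $q,\theta_1$ form a basis of $K_1^\times/K_1^{\times2}$.
* The field $K_2$ is unramified of even degree. In it $q$ is a square, and $p,\theta_2$ form a basis of $K_2^\times/K_2^{\times2}$.

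We use the standard description of $2$-descent ([Sch]; [St1, §4]). Write $\mathbb Q_p[\theta]=\mathbb Q_p[x]/(f)=\mathbb Q_p\times K_1\times K_2$. Then $H^1(\mathbb Q_p,J[2])$ is the group of square classes of $\mathbb Q_p[\theta]^\times$ with square norm. Dropping the first component gives
$$H^1(\mathbb Q_p,J[2])\cong K_1^\times/K_1^{\times2}\times K_2^\times/K_2^{\times2}.$$
The $2$-torsion point of $J_{f_m}$ attached to a monic factorization $f=hh^*$ has Kummer image
$$(-m)^{\deg h}h(\theta)+(-m)^{\deg h^*}h^*(\theta).$$

Now $-1$ is a square in $\mathbb Q_p$, and $h_1(\theta_2)\equiv\theta_2^2\pmod p$ is a square in $K_2$. Let $\eta=h_2(\theta_1)$, a unit of $K_1$. For $m=q^ip^j$ with $i,j\in\{0,1\}$, the choices $h=h_1$ and $h=h_2$ give
$$\alpha_i=(q^i\eta\,\theta_1,\ 1),\qquad \beta_j=(\eta,\ p^j\theta_2).$$
The four elements $\alpha_0,\alpha_1,\beta_0,\beta_1$ form a basis of $H^1(\mathbb Q_p,J[2])$. Since $\#L_p(m)=4$, we obtain, in additive notation,
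$$L_p(q^ip^j)=\mathbb F_2\alpha_i\oplus\mathbb F_2\beta_j .$$
These four planes are isotropic, so nondegeneracy forces
$$\langle\alpha_0,\alpha_1\rangle_p=\langle\beta_0,\beta_1\rangle_p=1.$$

*Step 3: choice of the twist.*

Let $S\subset H^1(\mathbb Q,J[2])$ consist of the classes satisfying the common local conditions at all $v\ne p$. A class of $S$ that vanishes at $p$ lies in $\operatorname{Sel}_2(J_f)$, so it is zero by hypothesis. Thus $S$ embeds in $H^1(\mathbb Q_p,J[2])$, and
$$\operatorname{Sel}_2(J_{f_m})=S\cap L_p(m).$$
By global reciprocity, $S$ is isotropic for $\langle\ ,\ \rangle_p$.

In particular, $S$ does not contain both $\alpha_0$ and $\alpha_1$. Choose $i$ with $\alpha_i\notin S$. If $S$ met both $L_p(q^i)$ and $L_p(q^ip)$ nontrivially, it would contain elements $\beta_0+\lambda\alpha_i$ and $\beta_1+\mu\alpha_i$. Their pairing is $1$, a contradiction. ∎

*Proof of Theorem 1.* Conditions (a) and (b) are open. They can be satisfied by polynomials with no $x^{2g}$ term, by translating $x$, since $p,q\nmid 2g+1$. Fix a ball $\Omega\subset\mathcal U_p$ on which (a) holds and to which (B) applies.

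Let $F_Y$ be defined by $f\in\Omega$, condition (b), and condition (c) for $\ell\le Y$. Let $\delta_Y$ be its density, and put $F_\infty=\bigcap_YF_Y$.

Each local condition in (c) has positive measure, because $x^{2g+1}-1$ or $x^{2g+1}-x$ is separable modulo $\ell$. By (D), the product of the local densities over $\ell>Y$ tends to $1$. Hence $\delta=\lim\delta_Y$ is positive. Again by (D), $F_\infty$ has density $\delta$.

By (B), the average over $F_Y$ of the number of nonzero Selmer elements vanishing at $p$ is $2/4$. The members of $F_Y$ for which localization at $p$ is not injective therefore have upper density at most $\delta_Y/2$ in $\mathcal F_g$. Letting $Y\to\infty$, we find that Proposition 3.1 applies to a set of lower density at least $\delta/2$.

Send each $f$ in this set to a twist $f_m$ with trivial Selmer group. This map is at most four-to-one and multiplies heights by at most $pq$. Its image has lower density at least
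$$\tfrac18\,\delta\,(pq)^{-g(2g+3)}>0.$$
All Jacobians in the image have rank $0$. By (C), they have trivial Mordell–Weil group outside a set of density $0$. ∎

## 4. A uniform 2-adic estimate

In this section $f\in\mathbb Z_2[x]$ is any monic separable polynomial of degree $2g+1$, and $1\le d<g$. A bar denotes reduction modulo $2$.

Write $A=J(\mathbb Q_2)=A'\times A''$, where $A'$ is finite of odd order and $A''$ is a finitely generated $\mathbb Z_2$-module. Define
$$\mathcal B(f)=\{\,Q+2A:\ Q\in A'',\ \ t+2^kQ\in W_d\text{ for some }t\in A',\ k\ge0\,\}\subset A/2A,$$
and put $\beta(f)=\#\mathcal B(f)/\#(A/2A)$. Our aim is to bound $\beta(f)$.

### 4.1. The Weierstrass model

Let $\mathcal X/\mathbb Z_2$ be obtained by gluing $y^2=f(x)$ to $y_1^2=x_1^{2g+2}f(1/x_1)$, where $x_1=1/x$ and $y_1=y/x^{g+1}$. Its special fibre $\bar{\mathcal X}$ is geometrically integral of arithmetic genus $g$, and is smooth at $\infty$.

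Write $\bar f=b_0^2+xb_1^2$ with $\deg b_1=g$. The normalization $\nu:\mathbb P^1\to\bar{\mathcal X}$ has coordinate $\sqrt x$. The singular points lie over the irreducible factors of $b_1$.

The group scheme $\mathcal G=\operatorname{Pic}^0_{\mathcal X/\mathbb Z_2}$ is smooth and separated, with generic fibre $J$ [BLR, §9.3, Theorem 1]. Thus $G=\mathcal G(\mathbb Z_2)$ is an open subgroup of $A$. Put
$$c=[A:G],\qquad \tau=\#G[2].$$

Over $\overline{\mathbb F}_2$, the square of a local function on $\bar{\mathcal X}$ is a function of $x$. The square of a degree zero line bundle is therefore pulled back from the $x$-line, and so is trivial. Hence multiplication by $2$ is zero on $\bar{\mathcal G}$. In particular, $\bar{\mathcal G}$ is connected and unipotent, and $\#\bar{\mathcal G}(\mathbb F_2)=2^g$.

Choose formal coordinates $z=(z_1,\dots,z_g)$ along the identity of $\mathcal G$. For $k\geq 1$, let $G_k\subset G$ be the subgroup given by $z\in2^k\mathbb Z_2^g$. Then $[G:G_1]=2^g$ and $2G\subset G_1$. In particular, $G\subset A''$.

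The doubling series vanishes modulo $2$, so it has the form
$$[2](z)=2z+2\cdot(\text{integral terms of degree}\ge2).$$
Thus $2^kG\subset G_k$. The logarithm $\log:A\to\mathbb Q_2^g$ is given on $G_1$ by $\log R=\lim_j2^{-j}z(2^jR)$. For $R\in G_k$, consecutive terms of this sequence are congruent modulo $2^{2k+j}$. Therefore
$$\log R\equiv z(R)\pmod{2^{2k}}\qquad(R\in G_k,\ k\ge1).\tag{1}$$
It follows that $\log$ maps $G_1$ isomorphically onto $2\mathbb Z_2^g$. Since $2G\subset G_1$, the kernel of $\log$ on $G$ is $G[2]$, and
$$\log G\subset\mathbb Z_2^g,\qquad[\mathbb Z_2^g:\log G]=\tau.\tag{2}$$

### 4.2. Local equations for $W_e$

**Lemma 4.1.** *Every line bundle on $C$ extends to a $\mathbb Z_2$-flat coherent sheaf on $\mathcal X$ whose reduction is torsion-free of rank one. The extension is unique up to isomorphism.*

*Proof.* Write the bundle as $\mathcal O(e\infty-D)$ with $D$ effective. Let $\mathcal I$ be the ideal sheaf of the schematic closure of $D$. This closure is flat, so $\bar{\mathcal I}$ is a nonzero ideal sheaf on $\bar{\mathcal X}$. Then $\mathcal I(e\infty)$ is an extension of the required kind.

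Given two extensions, scale an isomorphism of their generic fibres to a homomorphism on $\mathcal X$ with nonzero reduction. The reduction is injective, and hence bijective because the Euler characteristics agree. Nakayama's lemma and flatness finish the proof. ∎

For $P\in A$ and $e\in\mathbb Z$, let $\mathcal L_{P,e}$ be the extension of the line bundle of class $P+e\infty$. Its Euler characteristic on either fibre is $e+1-g$. For $R\in G$, the sheaf $\mathcal L_{R,0}$ is invertible, and $\mathcal L_{P+R,e}=\mathcal L_{P,e}\otimes\mathcal L_{R,0}$.

**Lemma 4.2.** *Let $P\in A$ and $e\ge0$. Put $h=h^0(\bar{\mathcal L}_{P,e})$ and $h'=h^1(\bar{\mathcal L}_{P,e})$. Then $h-h'=e+1-g$ and $h\le e+1$. Moreover, there is an $h'\times h$ matrix*
$$M(z)=M_0+M_1(z)+(\text{terms of degree}\ge2)$$
*over $\mathbb Z_2[[z]]$, with $\bar M_0=0$ and $M_1$ linear, such that:*

1. *for $R\in G_1$, we have $P+R\in W_e$ if and only if $M(z(R))$ has nonzero kernel;*
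2. *for every nonzero $s\in\mathbb F_2^h$, the map $\mathbb F_2^g\to\mathbb F_2^{h'}$, $\xi\mapsto\bar M_1(\xi)s$, is surjective.*

*Proof.* Write $\mathcal L=\mathcal L_{P,e}$. A nonzero section of a torsion-free rank one sheaf embeds $\mathcal O_{\bar{\mathcal X}}$ in it with finite cokernel. Such a sheaf therefore has Euler characteristic at least $1-g$. If $h>0$, this applies to $\bar{\mathcal L}(-(h-1)\infty)$ and gives $h\le e+1$.

Let $\mathcal P$ be the universal line bundle on $\mathcal X$ over $\mathbb Z_2[[z]]$. The cohomology of the flat sheaf $\mathcal L\otimes\mathcal P$ is computed, after any base change, by a two-term complex of finite free modules [M1, §5]. After splitting off acyclic summands, we may assume that its differential $M(z)$ vanishes modulo the maximal ideal. The ranks are then $h$ and $h'$. Assertion 1 follows by base change.

For assertion 2, specialize to $\mathbb F_2[\epsilon]/(\epsilon^2)$ by $z\mapsto\epsilon\xi$. This identifies $\bar M_1(\xi)$ with the connecting map $H^0(\bar{\mathcal L})\to H^1(\bar{\mathcal L})$ of the resulting first order deformation. That map is cup product with $\xi\in\operatorname{Lie}\bar{\mathcal G}=H^1(\mathcal O_{\bar{\mathcal X}})$. Thus $\xi\mapsto\bar M_1(\xi)s$ is the map on $H^1$ induced by $s:\mathcal O_{\bar{\mathcal X}}\to\bar{\mathcal L}$. It is surjective because $s$ is injective with finite cokernel. ∎

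For an $h'\times h$ matrix $N$ over $\mathbb Q_2$, let $\Gamma(N)\subset\mathbb F_2^h\oplus\mathbb F_2^{h'}$ be the reduction of the saturated lattice
$$\{(s,Ns):s\in\mathbb Q_2^h\}\cap\mathbb Z_2^{h+h'}.$$
It is a subspace of dimension $h$. Below, two matrices over $\mathbb Q_2$ are *congruent modulo $2$* if their difference has entries in $2\mathbb Z_2$.

**Lemma 4.3.** *Take $e=d$ in Lemma 4.2.*

1. *To each $h$-dimensional subspace $\Gamma\subset\mathbb F_2^h\oplus\mathbb F_2^{h'}$ one can attach a set $Z(\Gamma)\subset\mathbb F_2^g$ of size at most $2^{d+1}$ with the following property. If $u\in\mathbb Z_2^g$ and some matrix congruent to $N+M_1(u)$ modulo $2$ has nonzero kernel, then $\bar u\in Z(\Gamma(N))$.*
2. *For fixed matrices $N',N''$, the subspace $\Gamma(2^{-k}N'+N'')$ takes at most $2h+1$ values as $k$ ranges over $\mathbb Z$.*

*Proof.* Put
$$Z(\Gamma)=\{\xi:\ \bar M_1(\xi)s=w\text{ for some }(s,w)\in\Gamma\text{ with }s\ne0\}.$$
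By Lemma 4.2, each pair $(s,w)$ contributes $2^{g-h'}$ vectors. So $\#Z(\Gamma)\le2^{h+g-h'}=2^{d+1}$. If $s$ is a primitive integral vector in the kernel in question, then $Ns$ is integral and congruent to $M_1(u)s$ modulo $2$. This proves assertion 1.

The graph of $TN'+N''$ has Plücker vector $\sum_{j=0}^hT^jw_j$ for certain fixed vectors $w_j$. The Plücker point of $\Gamma(2^{-k}N'+N'')$ is obtained by setting $T=2^{-k}$, scaling to a primitive vector, and reducing.

Let $v(w_j)$ be the least valuation of a coordinate of $w_j$. The function $k\mapsto\min_j(v(w_j)-jk)$ on $\mathbb R$ has at most $h$ break points. On each of the at most $h+1$ complementary intervals, a single index $j$ attains the minimum, and the reduced Plücker point is that of $w_j$. This proves assertion 2. ∎

### 4.3. A count on the special fibre

**Lemma 4.4.** *For each $P\in A$, at most $2g\cdot2^{d+1}$ of the cosets of $G_1$ in $P+G$ meet $W_d$.*

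*Proof.* Put $\mathcal N=\bar{\mathcal L}_{P,d}$. By semicontinuity, it suffices to count the $\mathcal M\in\operatorname{Pic}^0(\bar{\mathcal X})$ with $H^0(\mathcal N\otimes\mathcal M)\ne0$.

Write $\nu^*\mathcal N/\text{torsion}=\mathcal O(e)$. Let $B$ be the product of the completed local rings of $\mathbb P^1$ at the points above the singularities, with additive Haar measure of total mass $1$. Trivialize $\mathcal O(e)$ at these points. Then $\mathcal N\subset\nu_*\mathcal O(e)$ is the subsheaf cut out by an open subgroup $\Lambda\subset B$. Comparing Euler characteristics gives
$$2^{e+1}\operatorname{vol}\Lambda=2^{d+1-g}.$$

Since $\operatorname{Pic}^0(\mathbb P^1)=0$, there is a surjective homomorphism $B^\times\to\operatorname{Pic}^0(\bar{\mathcal X})$ such that twisting by the image of $u$ replaces $\Lambda$ by $u\Lambda$. The proportion of twists having a nonzero section is therefore at most
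$$\sum_{0\ne s\in H^0(\mathcal O(e))}\frac{\operatorname{vol}(\Lambda\cap sB^\times)}{\operatorname{vol}(sB^\times)}.$$

Group the terms by the orbit $sB^\times$. If $[B:sB]=2^j$, this orbit has volume $2^{-j}\operatorname{vol}B^\times$. The global sections in it all vanish on one divisor of degree $j$, so there are at most $2^{e+1-j}$ of them. Distinct orbits are disjoint, so the sum is at most
$$\frac{2^{e+1}\operatorname{vol}\Lambda}{\operatorname{vol}B^\times}=\frac{2^{d+1-g}}{\operatorname{vol}B^\times}.$$

Let $q_1\le\dots\le q_r$ be the sizes of the residue fields of $B$. We have $1\le r\le g$. The affine line over $\mathbb F_2$ has at most $2^k$ closed points of degree at most $k$, so $q_i\ge\max(2,i)$. Hence
$$\frac1{\operatorname{vol}B^\times}=\prod_{i=1}^r\frac{q_i}{q_i-1}\le2\prod_{i=2}^r\frac i{i-1}\le2g.$$
Multiplying by $\#\operatorname{Pic}^0(\bar{\mathcal X})=2^g$ gives the lemma. ∎

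### 4.4. The estimate

**Proposition 4.5.** *We have $\beta(f)\le8g\,c\,\tau\,2^{d-g}$.*

*Proof.* Write $[A'':G]=2^a$, so that $c=2^a\,\#A'$. We may assume $a\le g-d-2$, since otherwise the stated bound exceeds $1$.

Fix $t\in A'$ and a representative $Q_0$ of a coset of $G$ in $A''$. There are $c$ such pairs. Write $Q=Q_0+R$ with $R\in G$, and put $u=\log R\in\mathbb Z_2^g$. We count the values of $\bar u$ that can occur when $t+2^kQ\in W_d$.

*The case $k=0$.* The vector $\bar u$ depends only on $R$ modulo $G_1$. Lemma 4.4 gives at most $2g\cdot2^{d+1}$ values.

*The cases $1\le k\le2a$.* Apply Lemma 4.2 at $P=t+2^kQ_0$. We have $2^kR\in G_k$, so (1) gives
$$2^{-k}M(z(2^kR))\equiv2^{-k}M_0+M_1(u)\pmod2.$$
The matrix on the left has nonzero kernel. By Lemma 4.3, each $k$ gives at most $2^{d+1}$ values.

*The cases $k>2a$.* Apply Lemma 4.2 at $P=t$, so that one matrix $M(z)$ serves for all these $k$. We have $2^kQ\in G_{k-a}$ and $2(k-a)\ge k+1$. Hence (1) gives
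$$2^{-k}M(z(2^kQ))\equiv\bigl(2^{-k}M_0+M_1(\log Q_0)\bigr)+M_1(u)\pmod2.$$
By both parts of Lemma 4.3, all these $k$ together give at most $(2h+1)2^{d+1}\le(2d+3)2^{d+1}$ values.

In total, $\bar u$ takes at most
$$(2g+2a+2d+3)\,2^{d+1}\le8g\,2^d$$
values. By (2), each value of $\bar u$ leaves at most $\tau$ possibilities for $u$ modulo $2\log G$. Summing over the $c$ pairs $(t,Q_0)$, we see that the image of $\mathcal B(f)$ in $\log A/2\log A$ has at most $8g\,c\,\tau\,2^d$ elements. This group is a quotient of $A/2A$ of order $2^g$, and the proposition follows. ∎

## 5. The average of $c\tau$

Let $\psi(f)$ be the number of monic squarefree divisors of $\bar f$ of degree at most $g$.

**Lemma 5.1.** *We have $\tau\le\psi(f)$.*

*Proof.* The points $T\in A[2]$ correspond to the monic factorizations $f=f_1f_2$ over $\mathbb Z_2$ with $\deg f_1\le g$. By Lemma 4.1 and its proof, on the affine part of $\mathcal X$ the sheaf $\mathcal L_{T,0}$ is the ideal
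$$I=(f_1,y)=\mathbb Z_2[x]f_1\oplus\mathbb Z_2[x]y.$$
If $T\in G$, this ideal is invertible.

Suppose that an irreducible polynomial $\phi$ divides both $\bar f_1$ and $\bar f_2$. The relations $y\cdot f_1=f_1\cdot y$ and $y\cdot y=f_2\cdot f_1$ show that $\bar I/(\phi,y)\bar I$ has dimension $2$ over $\mathbb F_2[x]/(\phi)$. Then $I$ is not invertible.

So $T\in G$ forces $\bar f_1$ and $\bar f_2$ to be coprime. By Hensel's lemma, $f_1$ is then determined by the radical of $\bar f_1$. ∎

For $0\le m\le g$, let $\mathcal T_m$ be the space of triples $(U,V,S)$ in $\mathbb Z_2[x]$ with $U$ monic of degree $m$, $\deg V<m$, and $S$ monic of degree $2g+1-m$. Give it the Haar probability measure. Let $\mathcal T_m(f)$ be the subset on which $V^2+US=f$.

A triple in $\mathcal T_m(f)$ defines a divisor $D$ by $U(x)=0$, $y=V(x)$. By Mumford's description of the Jacobian [M2, Ch. IIIa], the map $D\mapsto[D-m\infty]$ identifies $\mathcal T_m(f)$ with an open subset of the $m$-dimensional manifold $(W_m\setminus W_{m-1})(\mathbb Q_2)$. Here $W_{-1}=\varnothing$.

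The forms $\omega_i=x^{i-1}dx/2y$, for $1\le i\le g$, are a $\mathbb Z_2$-basis of the global sections of the dualizing sheaf of $\mathcal X$. By duality they give a basis of the invariant differentials on $\mathcal G$. Let $\mu_m$ be the measure $|\omega_1\wedge\dots\wedge\omega_m|$ on $\mathcal T_m(f)$, with $\mu_0$ the counting measure.

At $D=\sum_j(x_j,y_j)$, the form $\omega_i$ restricts to $\sum_jx_j^{i-1}dx_j/2y_j$. The Vandermonde determinant gives
$$\omega_1\wedge\dots\wedge\omega_m=\pm\frac{dU}{\operatorname{Res}(U,2V)},\tag{3}$$
where $dU$ is the wedge of the differentials of the coefficients of $U$. Any other $\omega_{i_1}\wedge\dots\wedge\omega_{i_m}$ is this form times a symmetric integer polynomial in the $x_j$. Since $U$ has integral coefficients,
$$|\omega_{i_1}\wedge\dots\wedge\omega_{i_m}|\le\mu_m\quad\text{on }\mathcal T_m(f).\tag{4}$$

**Lemma 5.2.** *We have $c\le\sum_{m=0}^g2^{m-g}\mu_m(\mathcal T_m(f))$.*

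*Proof.* There are $2^gc$ cosets of $G_1$ in $A$. It suffices to show that each coset $P+G_1$ meets some $\mathcal T_m(f)$ in a set of measure at least $2^{-m}$.

Let $m$ be the least integer with $H^0(\bar{\mathcal L}_{P,m})\ne0$. Euler characteristics give $0\le m\le g$, and minimality gives $h^0(\bar{\mathcal L}_{P,m})=1$. By Lemma 4.2, the set $Z=(P+G_1)\cap W_m$ is cut out by a column $M(z)$ of $g-m$ power series. Their constant terms are even and their linear terms are independent modulo $2$. By Hensel's lemma, $Z$ is the graph of an analytic map on $(2\mathbb Z_2)^m$, in a suitable choice of $m$ of the coordinates $z_i$.

We claim that $Z\subset\mathcal T_m(f)$. Let $P'\in Z$ and $\mathcal L=\mathcal L_{P',m}$, so that $\bar{\mathcal L}\cong\bar{\mathcal L}_{P,m}$. Choose a section $s$ of $\mathcal L$ with $\bar s\ne0$. By minimality of $m$, the section $\bar s$ does not vanish at $\infty$. For the same reason, on the affine part it is not divisible by a nonconstant polynomial in $x$.

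Since $\bar s$ is injective, the cokernel $E$ of $s:\mathcal O_{\mathcal X}\to\mathcal L$ is finite free of rank $m$ over $\mathbb Z_2$. It is supported on the affine part. The sections of $\bar{\mathcal L}$ on the affine part form a free $\mathbb F_2[x]$-module of rank $2$, in which $\bar s$ is part of a basis. Thus $\bar E$ is a cyclic $\mathbb F_2[x]$-module.

By Nakayama's lemma, $E\cong\mathbb Z_2[x]/(U)$ with $U$ monic of degree $m$. The function $y$ acts on $E$ as some $V\in\mathbb Z_2[x]$ with $\deg V<m$, and $U\mid f-V^2$. The divisor of $s$ on $C$ has ideal $(U,y-V)$. This proves the claim.

Each $dz_i$ is a $\mathbb Z_2[[z]]$-linear combination of the invariant forms $\omega_j$. By (4), $\mu_m$ therefore dominates the Haar measure in the $m$ chosen coordinates on $Z$. Hence $\mu_m(Z)\ge2^{-m}$. ∎

**Proposition 5.3.** *On $\mathcal U_2$, the product $c\tau$ is bounded above by a measurable function with mean at most $g+3$.*

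*Proof.* By Lemmas 5.1 and 5.2, $c\tau$ is at most
$$\Psi(f)=\psi(f)\sum_{m=0}^g2^{m-g}\mu_m(\mathcal T_m(f)).$$
We first integrate $\Psi$ over all monic $f\in\mathbb Z_2[x]$ of degree $2g+1$.

The Jacobian determinant of $(U,V,S)\mapsto(U,V^2+US)$ is the determinant of $(\dot V,\dot S)\mapsto2V\dot V+U\dot S$. Up to sign, this is the determinant of multiplication by $2V$ modulo $U$, namely $\operatorname{Res}(U,2V)$. Its zero locus has measure zero in $\mathcal T_m$ and in each $\mathcal T_m(f)$. By (3) and the change of variables formula,
$$\int\psi(f)\,\mu_m(\mathcal T_m(f))\,df=\int_{\mathcal T_m}\psi(V^2+US).\tag{5}$$

Let $\phi\in\mathbb F_2[x]$ be monic and squarefree of degree at most $g$. Fix $U$ and write $\phi=\phi_1\phi_2$ with $\phi_1=\gcd(\phi,\bar U)$.

* The factor $\phi_1$ divides $\bar V^2+\bar U\bar S$ exactly when it divides $\bar V$. This has probability $2^{-\deg\phi_1}$, because $\deg\phi_1\le m$.
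* Given $V$, divisibility by $\phi_2$ prescribes $\bar S$ modulo $\phi_2$. This has probability $2^{-\deg\phi_2}$, because $\deg\phi_2<\deg S$.

So $\phi$ divides $\bar V^2+\bar U\bar S$ with probability $2^{-\deg\phi}$. There are $2^j$ monic squarefree polynomials of degree $j$ for $j=0,1$, and $2^{j-1}$ for $j\ge2$. Thus (5) equals $(g+3)/2$, and
$$\int\Psi(f)\,df=(1-2^{-g-1})(g+3).$$

The function $\Psi$ is invariant under $x\mapsto x+r$ for $r\in\mathbb Z_2$. As $2g+1$ is a $2$-adic unit, $\Psi$ has the same mean on the polynomials with no $x^{2g}$ term. Finally, $\operatorname{vol}\mathcal U_2\ge1-2^{-g-1}$. ∎

## 6. Proof of Theorem 2

We first show that $\mathcal B(f)$ is locally constant outside a set of measure zero in $\mathcal U_2$.

Work over a ball $\Omega$ with a trivialization as in (A), and fix $\sigma\in A/2A$. Multiplication by an element of $\mathbb Z_2^\times$ does not change a class in $A''/2A''$. Hence $\{f\in\Omega:\sigma\in\mathcal B(f)\}$ is the projection of
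$$\{(f,t,Q,\lambda)\in\Omega\times A'\times A''\times\mathbb Z_2:\ Q\in\sigma,\ \lambda\ne0,\ t+\lambda Q\in W_d\subset J_f\}.$$
The ambient space is a finite union of $2$-adic polydiscs. The displayed set is semianalytic, because $(\lambda,Q)\mapsto\lambda Q$ is locally analytic and the loci $W_d$ form a closed subscheme of the universal Jacobian. By (E), the boundary of its projection has measure zero. There are finitely many $\sigma$, so the assertion follows.

Consequently, up to a set of measure zero, $\mathcal U_2$ is a countable disjoint union of balls $\Omega_i$ on which $\mathcal B(f)$ is constant and to which (B) applies. Let $\beta_i$ be the value of $\beta$ on $\Omega_i$.

Now suppose that $f\in\mathcal F_g$, that $J(\mathbb Q)$ is torsion-free, and that $0\ne P\in W_d(\mathbb Q)$. By the Mordell–Weil theorem, we can write $P=2^kQ$ with $k\geq 0$ and $Q\in J(\mathbb Q)\setminus2J(\mathbb Q)$. Then $Q$ defines a nonzero element of $\operatorname{Sel}_2(J)$. Writing $Q=Q'+Q''$ in $A'\times A''$ and taking $t=2^kQ'$, we see that the local image of this element lies in $\mathcal B(f)$.

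By (B) and (C), the $f\in\mathcal F_g\cap\Omega_i$ with $W_d(\mathbb Q)\ne\{0\}$ therefore have relative upper density at most $2\beta_i$. The complement of a sufficiently large finite union of the balls $\Omega_i$ has arbitrarily small density. Hence the upper density of all $f\in\mathcal F_g$ with $W_d(\mathbb Q)\ne\{0\}$ is at most
$$\frac{2}{\operatorname{vol}\mathcal U_2}\int_{\mathcal U_2}\beta(f)\,df\ \le\ 2\cdot8g\,2^{d-g}\cdot(g+3),$$
by Propositions 4.5 and 5.3. Together with Lemma 2.1, this proves Theorem 2. ∎
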